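# Finding topological subgraphs in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a deterministic algorithm that, for every fixed graph $H$, decides in time $O(|V(G)|)$ whether a graph $G$ contains a subdivision of $H$, and finds one if it does. This improves the cubic algorithm of Grohe, Kawarabayashi, Marx, and Wollan to the optimal dependence on $G$. If some branch vertices are prescribed, the running time is $O(|V(G)|+|E(G)|)$.

As corollaries, we obtain linear-time algorithms for $k$-DISJOINT PATHS and for minor testing, where the best previous bounds were almost linear, and for testing weak and strong immersions.

## 1 Introduction

A graph $H$ is a *topological subgraph* of $G$ if some subgraph of $G$ arises from $H$ by subdividing edges. The images of the vertices of $H$ are the *branch vertices*. Testing for this relation is NP-complete when $H$ is part of the input. Grohe, Kawarabayashi, Marx, and Wollan [10] showed that it can be done in time $f(H)\cdot|V(G)|^3$, and we know of no faster published algorithm for general graphs. We reduce the exponent to 1.

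We write $\|G\|=|V(G)|+|E(G)|$ for the *size* of $G$. The notation $O_k(\cdot)$ hides a factor computable from $k$.

**Theorem 1.1.** *Given graphs $H$ and $G$, one can in time $O_H(|V(G)|)$ find a subdivision of $H$ in $G$ or decide that there is none.*

This follows from a rooted version.

**Theorem 1.2.** *Given graphs $H$ and $G$ and a partial injection $\rho$ from $V(H)$ to $V(G)$, one can in time $O_H(\|G\|)$ find a subdivision of $H$ in $G$ whose branch vertices agree with $\rho$, or decide that there is none.*

The rooted problem contains the two main algorithmic problems of graph minor theory, $k$-DISJOINT PATHS and minor testing. Robertson and Seymour [22] solved these in cubic time, and Kawarabayashi, Kobayashi, and Reed [12] in quadratic time. Korhonen, Pilipczuk, and Stamoulis [16] reached $\|G\|^{1+o(1)}$. They suggested topological subgraphs as a further target for their method, and remarked that linear time seems to require different techniques. Linear-time algorithms were known for restricted inputs, such as planar graphs [21] and graphs of bounded genus [7].

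**Corollary 1.3.** *$k$-DISJOINT PATHS can be solved in time $O_k(\|G\|)$. Whether $H$ is a minor of $G$ can be decided in time $O_H(|V(G)|)$. In both cases a solution is found if one exists. Every minor-closed class has an $O(|V(G)|)$ time membership test.*

We also treat immersions, defined in Section 6. For weak immersions, a cubic algorithm is given in [10]. For strong immersions, fixed-parameter tractability is conjectured there.

**Corollary 1.4.** *Whether $H$ has a weak immersion in $G$, and whether it has a strong one, can be decided in time $O_H(|V(G)|)$.*

Let us outline the algorithm. The algorithms of [10, 12, 16, 22] look for irrelevant vertices one at a time. In our algorithm irrelevance occurs only in the analysis. Suppose first that $G$ has no large clique minor. We cut $G$ into pieces of constant size whose boundaries have total size $\varepsilon\|G\|$. We prove that every piece contains an equivalent topological subgraph whose size is *linear* in its boundary. Replacing all pieces by brute force halves the graph, so repeating this takes linear time in total.

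The linear bound is an analogue, for topological subgraphs, of a theorem on minors by Baste, Sau, and Thilikos [2]. As they do, we start by bounding the treewidth by the square root of the boundary size. Replacing pieces by small certificates is the idea of separator-based sparsification [6], and shrinking by a constant factor in each round is familiar from Bodlaender's algorithm [3].

For general graphs we use Korhonen's linear-time decomposition into highly connected parts [15]. In a part with a large clique minor, the existence of a subdivision with given branch vertices is a local question, as in [10, 26]. We find suitable branch vertices in linear time. A bounded number of minimum-cost flows then gives an equivalent subgraph of bounded treewidth, to which the first case applies.

All algorithms are deterministic and run on a RAM, with graphs given by adjacency lists. We make no attempt to optimize the dependence on $H$.

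## 2 Folios

Graphs are finite and simple, and parallel edges arising in a union are merged. A *model* of $H$ in $G$ maps the vertices of $H$ to distinct branch vertices, and the edges of $H$ to paths between the corresponding branch vertices. The interiors of these paths are pairwise disjoint and contain no branch vertex. We also view a model as a subgraph of $G$. Throughout, $\delta\ge2$ is an integer bounding $\|H\|$. All constants in the paper are computable from the parameters on which they depend.

Let $B\subseteq V(G)$ be a set, called the *boundary*. A *$\delta$-context* for $(G,B)$ is a triple $(F,H,\rho)$, where $F$ is a graph with $V(F)\cap V(G)=B$, $H$ is a graph with $\|H\|\le\delta$, and $\rho$ is a partial injection from $V(H)$ to $V(F)$. We say that $G$ *satisfies* it if $H$ has a model in $F\cup G$ extending $\rho$. The context is *small* if $|V(F)\setminus B|\le\delta$.

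The *$\delta$-folio* of $(G,B)$ is the set of small $\delta$-contexts that $G$ satisfies, up to renaming vertices outside $B$. This is a variant of the extended folio of [10]. The number of possible folios is bounded in terms of $\delta$ and $|B|$.

**Lemma 2.1.** *If $(G,B)$ and $(G',B)$ have the same $\delta$-folio, then they satisfy the same $\delta$-contexts.*

*Proof.* Let $M$ be a model showing that $G$ satisfies $(F,H,\rho)$. Take $B$ together with the part of $M$ outside $G$, and dissolve all vertices that are neither in $B$ nor branch vertices. This gives a small context $(F',H,\rho)$ satisfied by $G$, and hence by $G'$. Expanding the edges of $F'$ into the paths they came from gives a model in $F\cup G'$. □

### 2.1 Separations and replacements

A *separation* of $G$ is a pair $(X,Y)$ with $X\cup Y=V(G)$ and no edge between $X\setminus Y$ and $Y\setminus X$. Its *separator* is $X\cap Y$ and its *order* is $|X\cap Y|$. Let $\nu_G(P,Q)$ be the maximum number of disjoint $P$–$Q$ paths. By Menger's theorem, this is the least order of a separation with $P\subseteq X$ and $Q\subseteq Y$.

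**Definition 2.2.** A graph $G'$ with $B\subseteq V(G')\subseteq V(G)$ is a *$\delta$-reduct* of $(G,B)$ if

1. $G'$ has a model in $G$ that maps every vertex to itself, and
2. $(G',B)$ and $(G,B)$ have the same $\delta$-folio.

It is *faithful* if also $\nu_{G'}(P,Q)=\nu_G(P,Q)$ for all $P,Q\subseteq B$.

Condition 1 implies that every context satisfied by $G'$ is satisfied by $G$, so only the converse ever needs checking. A reduct of a reduct is a reduct. Every $(\delta+2|B|)$-reduct is a faithful $\delta$-reduct, because disjoint paths with prescribed ends in $B$ form a model of a graph of size at most $2|B|$. When an algorithm returns a reduct, it also returns the model in condition 1.

**Lemma 2.3.** *Let $G=G_1\cup G_2$ and $V(G_1)\cap(B\cup V(G_2))\subseteq B_1\subseteq V(G_1)$. If $G_1'$ is a $\delta$-reduct of $(G_1,B_1)$, then $G_1'\cup G_2$ is a $\delta$-reduct of $(G,B)$.*

*Proof.* Condition 1 is clear. Adding $G_2$ and $B_1$ to a context for $(G,B)$ gives a context for $(G_1,B_1)$. Apply Lemma 2.1. □

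### 2.2 Reducts of bounded size

A *linkage* is a set of disjoint paths, possibly with a single vertex. Its *pattern* is the family of the sets of ends of its paths. For $Z\subseteq V(G)$, let $\pi(G,Z)$ be the set of patterns of linkages with all ends in $Z$. We use the irrelevant vertex theorem of Robertson and Seymour. An explicit bound for it is given in [4].

**Theorem 2.4 ([22, 23]).** *There is a computable function $w$ such that if $\mathrm{tw}(G)>w(|Z|)$, then $\pi(G-v,Z)=\pi(G,Z)$ for some $v\notin Z$.*

The next proof pumps along linked separators, in the manner of Lagergren [17].

**Lemma 2.5.** *Let $Z\subseteq V(G)$. By taking a subgraph and dissolving vertices of degree two outside $Z$, one can obtain a graph $G'$ of size $O_{|Z|}(1)$ with $\pi(G',Z)=\pi(G,Z)$.*

*Proof.* A *$Z$-minor* of $G$ is a minor in which each vertex of $Z$ lies in its own branch set and names the resulting vertex. Taking a $Z$-minor cannot enlarge $\pi$. Let $G^*$ be a $Z$-minor with $\pi(G^*,Z)=\pi(G,Z)$ and with fewest vertices.

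It suffices to bound $|V(G^*)|$. Indeed, choose an edge of $G$ for each edge of $G^*$. In each branch set, take a minimal tree containing the ends of chosen edges and the vertex of $Z$, if there is one. Dissolving the other degree-two vertices of these trees gives $G'$.

By Theorem 2.4, $G^*$ has a rooted binary tree decomposition whose bags contain $Z$ and have at most $\omega=w(|Z|)+|Z|+1$ vertices. Let $m$ exceed the number of possible values of $\pi$ on $\omega$ numbered vertices. A *chain* is a sequence of separations $(X_i,Y_i)$ with $Z\subseteq X_1\subseteq X_2\subseteq\cdots$ and $Y_1\supsetneq Y_2\supsetneq\cdots$.

Each node defines a separation $(X,Y)$ whose separator is its bag, with $Y$ the union of the bags in its subtree. Descend from the root, always to the child with larger $Y$. In one step $|Y|$ falls to no less than $(|Y|-\omega)/2$. So if $|V(G^*)|$ exceeds a computable bound, there is a chain of $m^{\omega+1}$ separations of order at most $\omega$. Suppose this is the case.

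Let $s$ be least such that there is a chain of $m^{s+1}$ separations of order at most $s$. Cut this chain into $m^s$ blocks of $m$ consecutive members. Consider a block with first member $(X,Y)$ and last member $(X',Y')$. By Menger's theorem in $G^*[Y\cap X']$, either $s$ disjoint paths join their separators, or a separation of order less than $s$ lies between them. By the choice of $s$, the second outcome cannot hold for every block.

In a block with the first outcome, each separator $S_i$ has exactly one vertex on each of the $s$ paths. Number its vertices accordingly. There are $i<j$ with $\pi(G^*[Y_i],S_i)=\pi(G^*[Y_j],S_j)$ under these numberings. Keep $G^*[X_i]$, $G^*[Y_j]$ and the subpaths from $S_i$ to $S_j$, and contract those subpaths. This gives a $Z$-minor with fewer vertices, in which $G^*[Y_i]$ has been replaced by a copy of $G^*[Y_j]$.

A linkage with ends in $Z$ meets $G^*[Y_i]$ in a linkage with ends in $S_i$, and the copy contains one with the same pattern. So $\pi$ is unchanged, contradicting the choice of $G^*$. □

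**Lemma 2.6.** *There is a computable nondecreasing function $L$ such that every $(G,B)$ has a $\delta$-reduct of size at most $L(\delta,|B|)$.*

*Proof.* Fix a model for each context in the folio. Let $Z$ consist of $B$ and all vertices of $G$ that are branch vertices, or neighbors of branch vertices, in one of these models. Then $|Z|=O_{\delta,|B|}(1)$. Take $G'$ from Lemma 2.5.

We claim that $G'\cup G[Z]$ is a reduct. Let $M$ be one of the fixed models. The edges of $M\cap G$ at branch vertices lie in $G[Z]$. Deleting them from $M\cap G$ leaves a linkage with ends in $Z$, and we replace it by a linkage of $G'$ with the same pattern. □

## 3 Algorithmic framework

Our main algorithm has the following specification.

> FINDREDUCT
> Input: Graph $G$, set $B\subseteq V(G)$, integer $\delta$.
> Output: A faithful $\delta$-reduct of $(G,B)$ of size at most $L(\delta+2|B|,|B|)$.

**Theorem 3.1.** FINDREDUCT *can be solved in time $O_{\delta,|B|}(\|G\|)$.*

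*Proof (of Theorems 1.1 and 1.2 and Corollary 1.3).* For Theorem 1.2, take $\delta\ge\|H\|$ and let $B$ be the image of $\rho$. Solve the problem in the reduct by brute force, and expand the edges of the solution into paths of $G$.

By Mader's theorem [19], there is a constant $c_H$ such that every graph with $n$ vertices and at least $c_Hn$ edges contains a subdivision of $H$. So for Theorem 1.1 we read only the first $c_H|V(G)|$ edges.

$k$-DISJOINT PATHS is the case where $H$ is a matching and $\rho$ is total. A graph has $H$ as a minor if and only if it contains a subdivision of a graph of size $O_H(1)$ that has $H$ as a minor, and we try all these graphs. The last statement of Corollary 1.3 follows from the Graph Minor Theorem. □

We need one auxiliary algorithm.

> FINDREDUCTORCLIQUE
> Input: Graph $G$, set $B\subseteq V(G)$, integers $\delta,t\ge2$.
> Output: A $\delta$-reduct of $(G,B)$ of size at most $L(\delta,|B|)$, or the branch sets of a $K_t$-minor of $G$.

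**Theorem 3.2.** FINDREDUCTORCLIQUE *can be solved in time $O_{\delta,|B|,t}(\|G\|)$.*

A graph is *$(q,k)$-unbreakable* if every separation $(X,Y)$ of order at most $k$ has $|X|\le q$ or $|Y|\le q$.

**Theorem 3.3.** *Given $q$,* FINDREDUCT *can be solved on $(q,2\delta)$-unbreakable graphs in time $O_{\delta,|B|,q}(\|G\|)$.*

It is essential that the order $2\delta$ does not depend on $|B|$, and that the size of the output does not depend on $q$. Section 4 derives Theorem 3.3 from Theorem 3.2, and Section 5 proves Theorem 3.2. Here we deduce Theorem 3.1, using the following result.

**Theorem 3.4 (Korhonen [15]).** *Given $G$ and $k$, one can compute in time $O_k(\|G\|)$ a tree decomposition such that adjacent bags share at most $k$ vertices and, for every bag, every separation of $G$ of order at most $k$ has a side containing at most $k$ vertices of that bag.*

*Proof (of Theorem 3.1).* Apply Theorem 3.4 to $G-B$ with $k=4\delta$, root the tree, and add $B$ to every bag. Let $\beta_x$ be the bag of a node $x$. Let $B_x$ be its intersection with the parent bag, with $B_x=B$ at the root. Then $|B_x|\le b:=4\delta+|B|$.

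Assign each edge to the highest node whose bag contains both its ends. Let $G_x$ consist of the bags and the assigned edges in the subtree of $x$.

*Claim.* Every separation $(X,Y)$ of $G_x$ of order at most $2\delta$ has a side with at most $b$ vertices of $\beta_x$.

The set $B_x\setminus B$ has at most $4\delta$ vertices. By symmetry we may assume that at most $2\delta$ of them lie outside $Y$. Add $B_x$ and $V(G)\setminus V(G_x)$ to $Y$, and delete $B$ from both sides. This gives a separation of $G-B$ of order at most $4\delta$, and the claim follows from Theorem 3.4. ◇

Working upwards, we compute a faithful $\delta$-reduct $R_x$ of $(G_x,B_x)$ of size at most $\ell:=L(\delta+2b,b)$. There are three steps at each node $x$.

**Step 1. Replace the children.** Let $G_x'$ consist of $\beta_x$, the edges assigned to $x$, and the graphs $R_y$ for the children $y$ of $x$. By Lemma 2.3, it is a $\delta$-reduct of $(G_x,B_x)$.

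Moreover, $\nu_{G_x'}(P,Q)=\nu_{G_x}(P,Q)$ for all $P,Q\subseteq\beta_x$. To see this, exchange $G_y$ and $R_y$ for one child at a time, in either direction. Given a separation $(X,Y)$, faithfulness lets us replace its restriction to the old graph by a separation of the new one of no larger order, with $X\cap B_y$ in the first side and $Y\cap B_y$ in the second. Thus $G_x'$ is faithful. The Claim says that $\nu(P,Q)>2\delta$ for all $P,Q\subseteq\beta_x$ of size $b+1$, so it also holds for $G'_x$.

**Step 2. Delete repeated components.** Each component of $G_x'-\beta_x$ has at most $\ell$ vertices and at most $b$ neighbors. Call two components *twins* if an isomorphism between them preserves all adjacencies to $\beta_x$. Obtain $G_x''$ by keeping only $d=\delta(b+1)$ members of each larger twin class. The classes are found by computing canonical forms and radix sorting, with the vertices of $\beta_x$ numbered locally.

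A model in any $\delta$-context meets at most $d$ members of a class: at most $\delta$ contain branch vertices, and the model has at most $\delta b$ edges at their common neighbors. Permuting twins moves the model into the members that were kept. So $G''_x$ is a $\delta$-reduct.

Since $d>b$, a separator of size at most $b$ misses a kept member of each class that was trimmed. The deleted members can be put on the same side as that member. Hence every separation of $G''_x$ of order at most $b$ extends to $G_x'$ with the same separator. So $G''_x$ is faithful and satisfies the Claim.

**Step 3. Reduce.** Let $(X,Y)$ be a separation of $G_x''$ of order at most $2\delta$, say with $|X\cap\beta_x|\le b$. At most $2\delta$ components of $G_x''-\beta_x$ meet the separator. Every other component meeting $X$ has all its neighbors in $X\cap\beta_x$, and so belongs to one of $O_{b,\ell}(1)$ twin classes. Thus $G_x''$ is $(q,2\delta)$-unbreakable for some $q=O_{\delta,b}(1)$. Apply Theorem 3.3 to $(G''_x,B_x)$ to obtain $R_x$.

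The time spent at $x$ is $O_{\delta,b}(\|G_x'\|+1)$. These terms have linear sum, since the decomposition has linear size. The reduct at the root is the output. Its model in $G$ is obtained by expanding edges from the root downwards, within the same time bound. □

## 4 Using a large clique minor

In this section we prove Theorem 3.3, assuming Theorem 3.2. We begin with two tools.

**Lemma 4.1 (Robertson and Seymour [22, (5.4)]).** *Let $S\subseteq V(G)$, and let a $K_t$-minor of $G$ be given with $t\ge 3|S|/2$. Suppose that no separation $(X,Y)$ of order less than $|S|$ has $S\subseteq X$ and a branch set disjoint from $X$. Then for every partition $S_1,\dots,S_j$ of $S$ there are disjoint connected subgraphs $T_1,\dots,T_j$ with $V(T_i)\cap S=S_i$.*

The second tool is in the spirit of treewidth reduction [20].

**Lemma 4.2.** *Let $G_0$ be a spanning subgraph of $G$ of treewidth at most $w$, and let $s\le\nu_G(P,Q)$. In time $O_s(\|G\|)$ one can find $s$ disjoint $P$–$Q$ paths whose union with $G_0$ has treewidth at most $w+2s$.*

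*Proof.* Choose the paths to use as few edges outside $G_0$ as possible. This is a minimum-cost flow problem with costs 0 and 1, solved by $s$ shortest augmenting paths. With the usual potentials, reduced costs are nonnegative integers and the sink is at distance at most $|E(G)|$. So Dijkstra's algorithm with buckets, stopped at the sink, takes linear time.

Let $G_1$ be the union of $G_0$ and the paths, and shrink $P$ and $Q$ to the ends of the paths. Every system of $s$ disjoint $P$–$Q$ paths in $G_1$ uses all of $E_1=E(G_1)\setminus E(G_0)$. From this property we show, by induction on $|E_1|$, that $G_1$ has a tree decomposition of width at most $w+2s$ in which each of $P$ and $Q$ lies in a bag.

If $E_1=\emptyset$, add $P\cup Q$ to all bags of a decomposition of $G_0$. Otherwise let $e\in E_1$. By Menger's theorem, $G_1-e$ has a separation $(X,Y)$ with $P\subseteq X$, $Q\subseteq Y$ and separator $S$ of size $s-1$. The edge $e$ joins some $x\in X\setminus Y$ to some $y\in Y\setminus X$.

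The path systems in $G_1$ are exactly the combinations of $e$, a system from $P$ to $S+x$ in $G_1[X]$, and a system from $S+y$ to $Q$ in $G_1[Y]$. None uses an edge inside $S$. So induction applies to both sides, and we join the two decompositions through the bag $S\cup\{x,y\}$. □

Until the end of Section 4.2 we work under the following hypothesis.

> **Hypothesis 1.** The graph $J$ is $(q,2\delta)$-unbreakable, a $K_{q+5\delta}$-minor of $J$ is given, and $\|H\|\le\delta$. Linear time means $O_{q,\delta}(\|J\|)$.

A *placement* is an injection $\phi:V(H)\to V(J)$. It is *feasible* if it extends to a model. For a partial injection $\psi$, form $J_\psi$ by replacing each vertex $\psi(u)$ with copies $z_{u,e}$, one for each edge $e$ of $H$ at $u$. The copies inherit the adjacencies of $\psi(u)$. If $u$ is isolated, this just deletes $\psi(u)$. Let $Z_\psi$ be the set of copies, so $|Z_\psi|\le2|E(H)|$. A placement $\phi$ is feasible exactly when $J_\phi$ has a *$\phi$-linkage*, that is, a linkage joining $z_{u,e}$ to $z_{v,e}$ for every edge $e=uv$.

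A *$\psi$-cut* is a separation $(X,Y)$ of $J_\psi$ with $Z_\psi\subseteq X$ and $|X\setminus Z_\psi|\le q$. A *minimum* $\psi$-cut is one of least order. This order is at most $|Z_\psi|$.

Given a $\psi$-cut, let $I$ be the union of the components of $J_\psi[X\setminus Y]$ that meet $Z_\psi$. Then
$$\big(Z_\psi\cup I\cup N(I),\ V(J_\psi)\setminus I\big)$$
is a $\psi$-cut whose separator lies in $X\cap Y$. We call cuts of this form *normal*.

A minimum cut can therefore be found in linear time by branching. Start with $X=Z_\psi$. For each undecided vertex of $X$, either put it in the separator, or put it in $I$ and add its neighbors to $X$. Abandon a branch when $|X\setminus Z_\psi|>q$.

**Lemma 4.3.** *Let $\phi$ be a placement, and let $(X,Y)$ be a minimum $\phi$-cut with separator $S$. Let $K_S$ be the complete graph on $S$.*

*(1) $\phi$ is feasible if and only if $J_\phi[X]\cup K_S$ has a $\phi$-linkage. In particular, feasibility can be tested in linear time.*

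*(2) Let $\phi$ be feasible, and let $J_0$ be a spanning subgraph of $J$ containing the given minor. In linear time one can add edges of $J$ to $J_0$ so that $\phi$ is feasible in the result and the treewidth grows by $O_{q,\delta}(1)$.*

*Proof.* Given a $\phi$-linkage in $J_\phi$, keep the vertices in $X$ of each path, in order. Consecutive ones are adjacent or both lie in $S$. This proves one direction of (1).

Let $W=(X\setminus Z_\phi)\cup\phi(V(H))$. Then $|W|\le q+\delta$ and $Y\setminus X=V(J)\setminus W$. Choose $4\delta$ branch sets avoiding $W$, and let $Q$ consist of one vertex from each.

We claim that for each $Q'\subseteq Q$ of size $|S|$, the graph $J_\phi[Y]$ has $|S|$ disjoint $S$–$Q'$ paths. If not, it has a separation $(X',Y')$ of order less than $|S|$ with $S\subseteq X'$ and $Q'\subseteq Y'$. Some branch set meeting $Q'$ misses the separator, and hence misses $X\cup X'$.

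Now $(X\cup X',Y')$ is a separation of $J_\phi$ of order less than $|S|$. Removing the copies and adding $\phi(V(H))$ to both sides gives a separation of $J$ of order at most $2|E(H)|+|V(H)|\le2\delta$. One branch set misses its first side, so all branch sets meet its second side. By unbreakability, the first side has at most $q$ vertices. Thus $(X\cup X',Y')$ is a $\phi$-cut of smaller order, a contradiction.

Let $J_1\subseteq J$ be any spanning subgraph that contains the minor and all edges at $W$, and for which $(J_1)_\phi[Y]$ contains such paths for every $Q'$. Then Lemma 4.1 applies to $S$ and the $4\delta$ branch sets in $(J_1)_\phi[Y]$. Indeed, if one of these sets misses the first side of a separation of order less than $|S|$, then so do all those missing the separator. There are at least $|S|$ of them, so the paths prevent the first side from containing $S$.

Suppose that $J_\phi[X]\cup K_S$ has a $\phi$-linkage. After shortcutting, the edges of $K_S$ that it uses form a matching. Apply Lemma 4.1 to the partition of $S$ into these pairs and singletons. This replaces the matching by disjoint paths with interiors in $Y\setminus X$. So $\phi$ is feasible in $J_1$. Taking $J_1=J$ completes (1).

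For (2), add all edges at $W$ to $J_0$. Then apply Lemma 4.2 in $J_\phi[Y]$ once for each $Q'$, adding the new edges each time. The graph $J_\phi[Y]$ differs from $J-W$ only by the vertices of $S$. So the treewidth grows by at most $|S|+2|S|\cdot2^{4\delta}+|W|$. □

**Lemma 4.4.** *Given a partial injection $\rho$, one can in linear time find a feasible placement extending $\rho$ or decide that there is none.*

Call a vertex *heavy* if its degree in $J$ exceeds $q+3\delta$, and *light* otherwise. In $J_\psi$, heavy vertices and their copies have degree greater than $q+2\delta$. So they never lie in $X\setminus Y$ for a $\psi$-cut $(X,Y)$.

Let $W_0$ be the image of $\rho$. Let $W_{i+1}\supseteq W_i$ be the set of vertices reachable from $W_i$ by a path of length at most $q+2\delta$ whose vertices, except possibly the last, are light. Then $|W_{\delta+1}|=O_{q,\delta}(1)$. We prove Lemma 4.4 by distinguishing two cases, as is done in [10].

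### 4.1 Case 1: Many heavy vertices

Suppose there is a set $U$ of $\delta$ heavy vertices outside $W_{\delta+1}$. We show that if some feasible placement $\phi$ extends $\rho$, then one with image in $W_{\delta+1}\cup U$ does. There are boundedly many such placements, and we test them all by Lemma 4.3.

Choose $0\le i\le\delta$ such that the image of $\phi$ misses $W_{i+1}\setminus W_i$. Let $\psi$ be the restriction of $\phi$ to $\phi^{-1}(W_i)$. Extend $\psi$ to a placement $\phi'$ by mapping the remaining vertices into $U$, and put $Z'=Z_{\phi'}\setminus Z_\psi$.

Let $(X,Y)$ be a normal minimum $\psi$-cut, with separator $S$. Then $X\setminus Z_\psi\subseteq W_{i+1}$. So $X$ induces the same graph in $J_\psi$, $J_\phi$ and $J_{\phi'}$, and in each of them $X\setminus S$ has no neighbor outside $X$. In particular, there is a $\phi'$-cut with first side $X\cup Z'$ and separator $S\cup Z'$.

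This cut is minimum. Take any normal $\phi'$-cut $(X^*,Y^*)$, and put $I=X^*\setminus Y^*$. Since the vertices of $U$ are heavy, $Z'$ lies in the separator, so every component of $I$ meets $Z_\psi$. Hence the vertices of $J$ represented in $I$, and all their neighbors, lie in $W_{i+1}$, which misses $U$. It follows that $X^*\setminus Z'$ is the first side of a $\psi$-cut with separator $(X^*\cap Y^*)\setminus Z'$. Therefore $|X^*\cap Y^*|\ge|S|+|Z'|$.

Now take a $\phi$-linkage. Keep the vertices in $X$ of each path, in order, and replace each end outside $X$ by the corresponding vertex of $Z'$. This is a $\phi'$-linkage in $J_{\phi'}[X\cup Z']\cup K_{S\cup Z'}$. By Lemma 4.3, $\phi'$ is feasible.

### 4.2 Case 2: Few heavy vertices

Otherwise $J$ has $O_{q,\delta}(1)$ heavy vertices. As observed for disjoint paths in [26], a criterion like Lemma 4.3(1) is expressible in first-order logic.

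Take the vertices $\phi(u)$ as free variables. A vertex of $J_\phi$ is either a vertex of $J$ different from these, or one of at most $2\delta$ named copies. A $\phi$-cut is described by listing the at most $q$ vertices of $X\setminus Z_\phi$ and saying which members of $X$ lie outside $Y$. The description is valid when those members have no neighbor outside $X$. So we can write a first-order formula stating that $\phi$ is a placement extending $\rho$, that some $\phi$-cut has a $\phi$-linkage in $J_\phi[X]\cup K_S$, and that no $\phi$-cut has smaller order.

For each heavy vertex and each vertex of $W_0$, introduce unary predicates marking that vertex and its neighborhood. Then delete the edges at heavy vertices. The resulting structure has bounded degree, and adjacency in $J$ is definable in it. On structures of bounded degree, one can in linear time find a tuple satisfying a fixed first-order formula or decide that there is none, with computable dependence on the formula and the degree [5, 14]. This proves Lemma 4.4. □

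### 4.3 Proof of Theorem 3.3

Put $\delta^*=\delta+2|B|$ and $t=q+6\delta$, and run FINDREDUCTORCLIQUE on $(G,B,\delta^*,t)$. If it returns a reduct, we are done. Otherwise let $G_0$ consist of all vertices of $G$, a spanning tree of each branch set, and one edge between each pair of branch sets. Its treewidth is at most $t^2$.

For each small $\delta$-context $(F,H,\rho)$, the graph $J=F\cup G$ satisfies Hypothesis 1 with $q+\delta$ in place of $q$. Use Lemma 4.4 to look for a feasible placement extending $\rho$. If there is one, apply Lemma 4.3(2) with $J_0=F\cup G_0$, and add the new edges to $G_0$. Finally, for all $P,Q\subseteq B$, use Lemma 4.2 to add $\nu_G(P,Q)$ disjoint $P$–$Q$ paths to $G_0$.

After these boundedly many linear-time steps, $G_0$ is a faithful $\delta$-reduct of treewidth at most some $w=O_{\delta,|B|,q}(1)$. It has no $K_{w+2}$-minor. So FINDREDUCTORCLIQUE on $(G_0,B,\delta^*,w+2)$ returns the required reduct. □

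## 5 No clique case

This section proves Theorem 3.2. Its main structural result is the following.

**Theorem 5.1.** *For all $\delta$ and $t$ there is a constant $c$ such that every $(G,B)$ with no $K_t$-minor has a $\delta$-reduct of size at most $c(|B|+1)$.*

Section 5.1 states the results we quote. Section 5.2 shows that large treewidth yields an edge that is irrelevant in every context, and Section 5.3 deduces Theorem 5.1. The algorithm follows in Sections 5.4 and 5.5.

### 5.1 Flat walls and combing

We use walls and their horizontal and vertical paths in the standard sense [25]. We need the Flat Wall Theorem [22, 13] with a treewidth bound that is linear in the height of the wall.

**Theorem 5.2 (Sau, Stamoulis, and Thilikos [25]).** *For every $t$ there are $a$ and $c_0$ with the following property. Let $r\ge3$ be odd, and let $G$ have no $K_t$-minor and treewidth greater than $c_0r$. Then there are a set $A$ of at most $a$ vertices, a separation $(X,Y)$ of $G-A$, an $r$-wall in $G[Y]$, and a set $U$ of* nodes *with $X\cap Y\subseteq U\subseteq Y$, such that:*

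*(i) every horizontal path of the wall meets $X\cap Y$;*

*(ii) every component of $G[Y\setminus U]$ has at most three neighbors in $U$, called its* attachments*;*

*(iii) the graph $T$ obtained from $G[U]$ by making the attachments of each component a clique can be drawn in a disc with $X\cap Y$ on the boundary.*

In the terminology of [25], $U$ is the set of nodes of the rendition, and (i) holds because the pegs lie in $X\cap Y$. Each component in (ii) lies in one flap, and its clique can be drawn in the cell of that flap.

Let $C_1,\dots,C_p$ be disjoint nested cycles in a plane graph. *Rails* for them are disjoint paths from $C_1$ to $C_p$, each of which meets every $C_i$ in a nonempty path. The next theorem is a special case of the linkage combing lemma, a refinement of Lemma 5.15 of [10]. Its constants are polynomial in the linkage function, which is bounded explicitly in [4].

**Theorem 5.3 (Golovach, Stamoulis, and Thilikos [8]).** *For every $k$ there are $h,s\ge1$ with the following property. Let $J=J_1\cup J_2$, where $J_1$ is drawn in a closed annulus and contains nested cycles $C_{-h},\dots,C_h$ with rails $P_1,\dots,P_{s+1}$. Suppose that $C_{-h}$ and $C_h$ bound the annulus and contain $V(J_1)\cap V(J_2)$. Then every linkage of at most $k$ nontrivial paths with no end in $J_1$ can be replaced by one with the same pattern whose part in the closed annulus between $C_{-1}$ and $C_1$ lies in $P_1\cup\dots\cup P_s$.*

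### 5.2 An irrelevant edge

Combing a model and then moving its branch vertices is a strategy used in [10, 9]. We need a single edge that works for all contexts at once.

**Lemma 5.4.** *For all $\delta$ and $t$ there is an integer $\alpha\ge1$ with the following property. If $G$ has no $K_t$-minor, $B\neq\emptyset$, and $\mathrm{tw}(G)+1>\alpha\sqrt{|B|}$, then $G-e$ is a $\delta$-reduct of $(G,B)$ for some edge $e$.*

*Proof.* Take $a$ from Theorem 5.2. Put $k=\delta+a$ and $\sigma=\delta+2k$, and take $h,s$ from Theorem 5.3. Let $\tau$ bound the number of $\delta$-folios on a fixed boundary of size at most $a+s$. Set
$$m=\tau(\sigma+1)+1,\qquad p=(2h+3)(m+1).$$
None of these numbers depends on $|B|$.

**A region avoiding $B$.** Apply Theorem 5.2 with $r$ a large multiple of $\sqrt{|B|}$, which is possible if $\alpha$ is large. For $1<j<r$, take the nodes on the union of the $j$th horizontal and $j$th vertical paths. These sets are nonempty by (i) and connected in $T$. Any two of them intersect or are adjacent in $T$, and each node lies in at most two of them. So they form a bramble, and $\mathrm{tw}(T)\ge r/2-2$ by [27]. Being planar, $T$ contains a wall of height $\Omega(r)$ by [24].

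Draw $T$ on the sphere, together with a new vertex adjacent to all of $X\cap Y$. Mark the new vertex, the nodes in $B$, and the attachments of all components meeting $B$. At most $3|B|+1$ vertices are marked. For large $r/\sqrt{|B|}$, the wall of $T$ has more than $3|B|+1$ subwalls of any prescribed constant height that bound pairwise disjoint closed discs. One of these discs contains no marked vertex.

In the interior of that disc, choose nested cycles $C_1,\dots,C_p$ of $T$, bounding closed discs $D_1\subset\dots\subset D_p$, with rails $P_1,\dots,P_{s+1}$. Call a component of $G[Y\setminus U]$ a *pocket* if it has an attachment in $D_p$. No node in $D_p$ belongs to $X\cup B$, and no pocket meets $B$.

**Levels.** A node in $D_p$ has *level* $\min\{i:\text{the node lies in }D_i\}$. All other vertices of $G-A$ outside the pockets have level $p+1$, and so do all vertices added by a context. The vertices of a pocket get the second smallest of the levels of its attachments, counted with multiplicity. If there is only one attachment, they get its level.

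Adjacent nodes of $T$ have levels differing by at most one. The attachments of a pocket form a clique of $T$, so the same holds for adjacent vertices of $G-A$. For $i<p$, let $V_i$ be the set of vertices of level at most $i$. Let $E_i$ be the set of edges of $G-A$ between levels $i$ and $i+1$. Note that $V_i\cap B=\emptyset$.

A *lift* of an edge $xy$ of $T$ is the edge itself if it belongs to $G$, and otherwise an $x$–$y$ path through a pocket. The level of that pocket lies between the levels of $x$ and $y$, so levels are monotone along a lift. Disjoint edges have disjoint lifts, since a pocket has at most three attachments.

Fix a lift of every rail edge. This turns the rails into disjoint walks $Q_1,\dots,Q_{s+1}$ in $G-A$. Levels are nondecreasing along each rail, and hence along each $Q_j$. Thus $Q_j$ contains exactly one edge $x_i^jy_i^j$ of $E_i$, where $x_i^j\in V_i$.

Let $G_i$ be $G[V_i\cup A]$ together with the edges $x_i^jy_i^j$ for $j\le s$. Give it the boundary $A\cup\{y_i^1,\dots,y_i^s\}$, and identify the boundaries for different $i$ by the index $j$.

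Call the numbers $(2h+3)j$ with $1\le j\le m$ *centers*. The *range* of a center $i$ is the interval $[i-h-1,i+h+1]$, and these ranges are disjoint. By the choice of $m$, there are $\sigma+2$ centers $i$ for which the graphs $G_i$ have the same $\delta$-folio. Let $i_0$ be the least of them. We show that
$$e=x_{i_0}^{s+1}y_{i_0}^{s+1}$$
is the required edge.

Let $(F,H,\rho)$ be a $\delta$-context, and let $M$ be a model of $H$ in $J=F\cup G$ extending $\rho$. Deleting $A$ and the branch vertices from $M$ leaves a linkage $\mathcal L$ of at most $k$ paths. Call its ends and the branch vertices outside $A$ *special*. There are at most $\sigma$ special vertices. So one of the chosen centers $i>i_0$ has no special vertex with level in its range.

*Claim.* $H$ has a model extending $\rho$ in $G_i\cup(J-V_i)$.

Call a pocket *clean* if it has no special vertex. Form $J'$ from $J-A$ as follows: delete each clean pocket and make its attachments a clique, and then delete the branch vertices and the one-vertex paths of $\mathcal L$. Omitting the vertices in clean pockets turns the other paths of $\mathcal L$ into a linkage of $J'$ with the same ends.

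Consider the closed annulus between $C_{i-h}$ and $C_{i+h}$. No node in it is special, and every pocket attached to a node in it is clean. So the part of $T$ in the annulus is a subgraph of $J'$, and the rest of $J'$ meets it only on the two bounding cycles. By Theorem 5.3, we can reroute the linkage so that its part between $C_{i-1}$ and $C_{i+1}$ lies in $P_1\cup\dots\cup P_s$. In particular, all its edges between levels $i$ and $i+1$ lie on these rails.

Lift the edges not in $J$ through clean pockets, using the fixed lifts for rail edges in the annulus. This gives disjoint walks. Since lifts are monotone, the only edges of $E_i$ they can use are the $x_i^jy_i^j$ with $j\le s$. Shorten the walks to paths, and restore the one-vertex paths and the part of $M$ at $A$ and at the branch vertices. The resulting model lies in $G_i\cup(J-V_i)$. ◇

Now $(J-V_i,H,\rho)$ is a context for $G_i$. By Lemma 2.1, there is also a model extending $\rho$ in the graph obtained from $G_{i_0}$ and $J-V_i$ by identifying $y_{i_0}^j$ with $y_i^j$ for $j\le s$.

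Replace each edge $x_{i_0}^jy_i^j$ of this graph by a path in the corresponding subwalk of $Q_j$. These paths are disjoint, and their interiors lie in $V_i\setminus V_{i_0}$. They avoid $e$, which lies on $Q_{s+1}$. So we obtain a model in $J-e$. □

### 5.3 Proof of Theorem 5.1

Call $(G,B)$ *irreducible* if it has no $\delta$-reduct of smaller size. It suffices to bound the size of irreducible pairs with no $K_t$-minor. Put $b=|B|$ and $c=L(\delta,147\alpha^2)$. By Lemma 2.6, $\|G\|\le c$ if $b\le147\alpha^2$. We show by induction that
$$\|G\|\le c\,(b-6\alpha\sqrt b)\qquad\text{whenever }b\ge49\alpha^2.$$
For $b\le147\alpha^2$ this holds because the bracket is at least 1.

Let $b>147\alpha^2$. By Lemma 5.4, $\mathrm{tw}(G)+1\le\alpha\sqrt b$. So $G$ has a separation $(X_1,X_2)$ with separator $S$ such that $|S|\le\alpha\sqrt b$ and $|B\setminus X_i|\le2b/3$ for $i=1,2$. Split $G$ into edge-disjoint graphs $G_1,G_2$ on $X_1,X_2$, and put $B_i=(B\cap X_i)\cup S$. Both pairs $(G_i,B_i)$ are irreducible by Lemma 2.3. The numbers $b_i=|B_i|$ satisfy
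$$b/3\le b_i\le 2b/3+\alpha\sqrt b<b,\qquad b\le b_1+b_2\le b+2\alpha\sqrt b.$$
By concavity, $\sqrt{b_1}+\sqrt{b_2}\ge(\sqrt{1/3}+\sqrt{2/3})\sqrt b\ge\frac43\sqrt b$. Induction now gives
$$\|G\|\le\|G_1\|+\|G_2\|\le c\,(b+2\alpha\sqrt b-8\alpha\sqrt b)=c\,(b-6\alpha\sqrt b).\qquad\square$$

### 5.4 Dividing into small pieces

A *division* of $(G,B)$ is a family of edge-disjoint subgraphs $G_i$, called *pieces*, with union $G$. The boundary $B_i$ consists of the vertices of $G_i$ that lie in $B$ or in another piece. The *cost* of the division is $\sum_i(|B_i|+1)$.

We use two standard facts about graphs $D$ with no $K_t$-minor.

(a) $|E(D)|=O_t(|V(D)|)$ by [19]. Hence $D$ has bounded degeneracy and $O_t(|V(D)|+1)$ cliques.

(b) For every $\eta>0$, one can delete at most $\eta|V(D)|$ vertices so that each remaining component has $O_{t,\eta}(1)$ vertices. This follows by applying the separator theorem of [1] recursively, as in [18].

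The greedy step in the next proof is taken from work on local partitions [11].

**Lemma 5.5.** *For all $t$ and $\varepsilon>0$ there is $0<\gamma\le1$ with the following property. Given $(G,B)$ with $|B|+1\le\gamma\|G\|$, one can in time $O_{t,\varepsilon}(\|G\|)$ either correctly report that $G$ has a $K_t$-minor, or find a division of cost at most $\varepsilon\|G\|$ into pieces of size $O_{t,\varepsilon}(1)$.*

*Proof.* We describe a procedure that succeeds when $G$ has no $K_t$-minor. If it gets stuck or exceeds the cost, we report a minor. Write $n=\|G\|$, and let $\gamma$ be chosen at the end.

Put $\Delta=\lceil2/\gamma\rceil$. Let $X$ consist of $B$ and the at most $\gamma n$ vertices of degree greater than $\Delta$, and let $D=G-X$. Let $\mu$ be the bound in (b) for $\eta=\gamma/(2\Delta)$. Call a nonempty connected set $K\subseteq V(D)$ *removable* if $|K|\le\mu$ and $|N_D(K)|\le\gamma|K|$.

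Every nonempty graph $D$ of maximum degree at most $\Delta$ with no $K_t$-minor has a removable set. Indeed, the components given by (b) contain at least $|V(D)|/2$ vertices, while the sizes of their neighborhoods sum to at most $\Delta\eta|V(D)|=\gamma|V(D)|/2$.

Repeatedly find a removable set $K$, add $N_D(K)$ to $X$, and delete $K\cup N_D(K)$ from $D$. To do this in linear time, keep a queue that initially holds all vertices. For a vertex taken from the queue, examine the boundedly many connected sets of size at most $\mu$ containing it. After a deletion, return to the queue the boundedly many vertices that were within distance $\mu$ of a deleted vertex.

When $D$ is empty, $|X|+1\le3\gamma n$. Each component of $G-X$ has at most $\mu$ vertices and at most $\mu\Delta$ neighbors.

Let $\mathcal S$ be the set of distinct neighborhoods of these components. We claim that
$$\sum_{S\in\mathcal S}(|S|+1)=O_t(|X|+1).\tag{1}$$
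Choose one component for each $S\in\mathcal S$, and go through them in turn, starting from the graph $G[X]$. If $S$ is not yet a clique, use a path through its component to add one missing edge. The final graph on $X$ is a minor of $G$. Each $S$ either contributed an edge to it or is one of its cliques, so $|\mathcal S|=O_t(|X|+1)$ by (a). Contracting each chosen component of $G-X$ to a vertex and applying (a) again gives (1).

Radix sort the components by neighborhood. Split each class into groups of $g=\lceil(\mu\Delta+1)/\gamma\rceil$ components, with at most one smaller group. Each group, with all its incident edges, is a piece. Each vertex and each edge of $G[X]$ is also a piece.

A full group costs at most $\gamma g$, so the full groups cost at most $\gamma n$ in total. The other pieces cost $O_t(|X|+1)$ by (1) and (a). The total cost is therefore at most $c_1\gamma n$, where $c_1$ depends only on $t$. Take $\gamma=\min\{1,\varepsilon/c_1\}$. □

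**Lemma 5.6.** *For all $\delta$ and $t$ there is $0<\gamma\le1$ with the following property. Given $(G,B)$ with $|B|+1\le\gamma\|G\|$, one can in time $O_{\delta,t}(\|G\|)$ either correctly report that $G$ has a $K_t$-minor, or find a $\delta$-reduct of size at most $\|G\|/2$.*

*Proof.* Apply Lemma 5.5 with $\varepsilon=1/(2c)$, where $c$ is from Theorem 5.1. Replace each piece $(G_i,B_i)$ by a smallest $\delta$-reduct, found by brute force in constant time. By Lemma 2.3, the result is a $\delta$-reduct of $(G,B)$. If $G$ has no $K_t$-minor, its size is at most $c\sum_i(|B_i|+1)\le\|G\|/2$. If it is larger, we report a minor. □

### 5.5 Proof of Theorem 3.2

Apply Lemma 5.6 repeatedly. If no minor is reported, we reach a $\delta$-reduct of size less than $(|B|+1)/\gamma$, and finish by brute force using Lemma 2.6. The sizes decrease geometrically, so the total time is linear. This includes composing the models of the successive reducts.

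If a minor is reported, then $G$ has a $K_t$-minor and it remains to find one. Choose $\delta'=O_t(1)$ such that having a $K_t$-minor is determined by the topological subgraphs of size at most $\delta'$. Let $\gamma'$ be the constant of Lemma 5.6 for $\delta'$ and $t$. Repeat the following round.

Delete isolated vertices and put $n=\|G\|$, so that $|E(G)|\ge n/3$. If $n<8/\gamma'$, find the minor by brute force. Otherwise choose any set $E_0$ of $\lfloor\gamma'n/8\rfloor$ edges, and let $B'$ be the set of their ends. Then
$$|B'|+1\le 3\gamma'n/8\le\gamma'\|G-E_0\|,$$
so Lemma 5.6 applies to $(G-E_0,B')$ with $\delta'$. If it reports a minor, continue with $G-E_0$. If it returns a reduct, continue with that reduct together with $E_0$. This graph has size at most $5n/8$, and it has a $K_t$-minor by Lemma 2.3.

Each round passes to a topological subgraph that still has a $K_t$-minor and has size at most $(1-\gamma'/16)n$. So the total time is again linear, including the time to expand the final minor back into the input graph. □

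## 6 Immersion

A *weak immersion* of $H$ in $G$ maps the vertices of $H$ to distinct vertices, and the edges of $H$ to pairwise edge-disjoint paths between the images of their ends. It is *strong* if no path has the image of a vertex in its interior. We adapt the reduction of [10] by adding hubs and leaves, so that it also covers strong immersions.

*Proof (of Corollary 1.4).* A subdivision is a strong immersion, so by Mader's theorem we may assume $\|G\|=O_H(|V(G)|)$. Put $k=\max\{2,\|H\|\}$ and $\ell=k(k^2+1)$.

Build a graph $G'$ as follows. For each $v\in V(G)$, take copies $v_1,\dots,v_k$ and a *hub* $v^*$ adjacent to them. For each edge $uv$, take a vertex adjacent to all copies of $u$ and $v$. Internally disjoint paths of $G'$ between copies or hubs project to edge-disjoint walks of $G$.

First use Theorem 1.1 to test whether $G'$ contains a subdivision of $K_\ell$, and suppose it does. Its branch vertices are copies, as all other vertices have degree at most $2k$. Choose $\ell'=k^2+1$ of them that are copies of distinct vertices. These vertices of $G$ are pairwise joined by edge-disjoint walks, and each lies on fewer than $k$ walks joining two others.

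Call a triple of these vertices *bad* if one member lies on the walk between the other two. There are at most $k\ell'$ bad triples. A random $k$-subset contains on average at most $k\ell'(k/\ell')^3<1$ of them. So $K_k$, and hence $H$, has a strong immersion in $G$, and both answers are yes.

Now suppose that $G'$ has no subdivision of $K_\ell$. Form $G''$ by attaching to each hub a new $K_\ell$ that shares only the hub with $G'$. Form $H''$ by attaching such a clique to each vertex $u$ of $H$. For the strong version, also attach $k-\deg_H(u)$ leaves to $u$. We claim that $H$ has an immersion of the relevant kind if and only if $H''$ has a model in $G''$.

Given an immersion, map each $u$ to the hub of its image, and map the attached cliques to each other. Route the $j$th edge of $H$ through the $j$th copies of the vertices on its path. In a strong immersion, exactly $k-\deg_H(u)$ copies of the image of $u$ remain unused, and they serve as the leaves.

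Conversely, take a model of $H''$. A subdivision of $K_\ell$ lies in a single block of $G''$, so the clique at $u$ fills the clique attached to some hub $v^*$. Map $u$ to $v$; this map is injective. If $u$ has an edge outside its clique, its degree forces its branch vertex to be $v^*$. The paths for the edges of $H$ therefore join hubs and stay in $G'$. Projecting and shortening them gives a weak immersion.

In the strong version, all $k$ edges $v^*v_j$ are used by paths for edges of $H''$ at $u$. So no path for an edge of $H$ not incident with $u$ contains a copy of $v$, and the immersion is strong.

Both $G'$ and $G''$ have size $O_H(|V(G)|)$, so two applications of Theorem 1.1 complete the proof. □
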